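\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\let\e=\varepsilon
\let\p=\partial
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Kn}{\mathrm{Kn}}
\newcommand{\ls}{\lesssim}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ms}{\mathsf}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\com}[2]{[\![#1,#2]\!]}

\begin{document}

\title[From steady Boltzmann to 2D supersonic Euler flows]{Convergence from the steady Boltzmann equation to 2D supersonic Euler flows with shocks and vortex sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Steady supersonic flows contain oblique shocks, expansion fans and vortex sheets, and the crossings of these waves create new ones. We derive such flows from the steady hard-sphere Boltzmann equation in a half plane. The incoming distribution is any nonnegative perturbation of a supersonic Maxwellian with small amplitude and small total variation. It may be discontinuous and need not be locally Maxwellian. For every Knudsen number we construct a solution whose total variation across the stream is bounded independently of the Knudsen number and of the distance from the inlet. As the Knudsen number vanishes, these solutions converge strongly to the entropy solution of the steady 2D compressible Euler equations whose inlet value is determined by the Knudsen layer. The proof uses an all-orders corrector whose first term resembles the viscosity-canceling corrector of Kim and La.
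\end{abstract}

\maketitle

\noindent\textit{\textbf{Introduction. }}Hilbert's sixth problem asks for a derivation of gas dynamics from kinetic theory. Many flows of aerodynamics are steady, supersonic and discontinuous. Their kinetic description is the steady Boltzmann equation
\begin{equation}\label{Boltzmann}
v_1\p_{x_1}F+v_2\p_{x_2}F=\frac1{\Kn}Q(F,F),
\end{equation}
where $F(x_1,x_2,v)\ge0$, $v\in\R^3$, and the \textit{Knudsen number} $\Kn$ is the mean free path in macroscopic units. We take hard spheres, so $Q$ is the symmetric bilinear operator with
\[
Q(F,F)(v)=\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\sigma|\{F(v')F(v_*')-F(v)F(v_*)\}\dd\sigma\dd v_*,
\]
$v'=v-((v-v_*)\cdot\sigma)\sigma$ and $v_*'=v+v_*-v'$. As $\Kn\to0$ one expects $F$ to approach a local Maxwellian $M_{\rho,\mathbf u,\theta}=\rho(2\pi\theta)^{-3/2}e^{-|v-\mathbf u|^2/2\theta}$ whose parameters solve the steady Euler equations
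\begin{equation}\label{Euler}
\operatorname{div}(\rho\mathbf u)=0,\quad
\operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla(\rho\theta)=0,\quad
\operatorname{div}\big(\rho\mathbf u(\tfrac12|\mathbf u|^2+\tfrac52\theta)\big)=0,
\end{equation}
with $\p_{x_3}=0$, together with the entropy inequality
\begin{equation}\label{entropy}
\operatorname{div}\big(\rho\mathbf u\log(\theta^{3/2}/\rho)\big)\ge0 .
\end{equation}

For the time-dependent equation, the limit toward smooth Euler flows goes back to Nishida \cite{Ni} and Caflisch \cite{Ca}. In one space dimension, Yu \cite{Yu} treated noninteracting shocks, and Huang-Wang-Wang-Yang \cite{HWWY} and Choe-Kang-Kim \cite{CKK} treated Riemann solutions. In the incompressible scaling, Kim-La \cite{KL} reached 2D flows with unbounded vorticity; see also Bae-Kim \cite{BK}.

The steady theory is much less developed. In several dimensions it concerns slow flows. Ukai-Asano \cite{UA} constructed flows past an obstacle at small speed, Esposito-Guo-Kim-Marra \cite{EGKM} derived the incompressible Navier-Stokes-Fourier system, and Esposito-Guo-Marra-Wu \cite{EGMW} justified the ghost effect. The results at finite Mach number that we know involve one space variable: shock profiles \cite{CN,LY}, Knudsen layers \cite{UYY}, and flows in a slab \cite{ELM}.

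On the fluid side, \eqref{Euler} is hyperbolic in the direction of a supersonic stream, and Glimm's scheme \cite{Gl} produces solutions of small total variation \cite{CZZ}. Such solutions of hyperbolic systems are limits of artificial viscosity by Bianchini-Bressan \cite{BB}, and of barotropic Navier-Stokes flows by Chen-Kang-Vasseur \cite{CKV}. Haspot-Jana \cite{HJ} extended the bounds of \cite{BB} to commuting viscosity matrices. These three works treat evolution problems. To our knowledge it has been an \textit{open problem} to derive two-dimensional solutions of \eqref{Euler} from \eqref{Boltzmann}, even smooth ones.

\subsubsection*{\textbf{A. Main Theorems}} Fix any supersonic speed $\mf u>\sqrt{5/3}$ and let $M=M_{1,(\mf u,0,0),1}$. We solve \eqref{Boltzmann} in the half plane $x_1>0$ with the inflow condition
\begin{equation}\label{inflow}
F(0,x_2,v)=M+\sqrt M f_b(x_2,v)\ge0\quad\text{for } v_1>0 .
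\end{equation}
Solutions are mild, that is, they satisfy the equation integrated along characteristics.

\begin{definition}[Size of the inflow]\label{def:size}
Give functions of $v$ the norm $|z|_3=\sup_v\br v^3|z(v)|$. We denote by $\delta$ the supremum plus the total variation, in this norm, of $x_2\mapsto f_b(x_2,\cdot)$.
\end{definition}

\textit{The first theorem provides the solutions, with a bound that does not see the Knudsen number.}

\begin{theorem}[Informal statement of Theorem \ref{main1}: Uniform Total Variation]
If $\delta$ is small, then for every $\Kn>0$ the problem \eqref{Boltzmann}, \eqref{inflow} has a unique solution near $M$. It is nonnegative, and its total variation in $x_2$ is $O(\delta)$ uniformly in $x_1>0$ and $\Kn>0$.
\end{theorem}

\textit{The second theorem identifies the limit.}

\begin{theorem}[Informal statement of Theorem \ref{main2}: Strong Convergence]
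As $\Kn\to0$, these solutions converge in $L^1_{\rm loc}$ of the half plane to $M_{\rho,\mathbf u,\theta}$. Here $(\rho,\mathbf u,\theta)$ is the solution of \eqref{Euler}--\eqref{entropy} of small total variation whose value at $(0,x_2)$ is the far field of the Knudsen layer generated by $f_b(x_2,\cdot)$.
\end{theorem}

\begin{remark}
No wave pattern is prescribed. Shocks may form, merge, and cross infinitely many vortex sheets and temperature jumps. The inflow does not depend on $\Kn$. If it is locally Maxwellian, its parameters are the inlet value of the limit. Thus every small inlet state of bounded variation is reached.
\end{remark}

\begin{remark}
The smallness of $\delta$ is essential to the proof, as it is to Glimm's theory. The limit is taken by compactness and uniqueness, and we obtain no rate for the fluid variables.
\end{remark}

\subsubsection*{\textbf{B. Novelties, difficulties and idea}} The first term of our corrector resembles the corrector of Kim-La \cite{KL}. They observe that the viscous error in an Euler limit is hydrodynamic, so the coercivity of the linearized collision operator cannot absorb it. It can, however, be canceled by a hydrodynamic corrector that is one order larger than the error.

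The same obstruction occurs here. Use the variables $(t,x)=(x_1,x_2)/\Kn$, and split the $x$-derivative of the conserved quantities into two acoustic parts $u_\pm$ and a contact part $u_0$. Formally, at the linear level,
\[
(\p_t+\lambda_j\p_x)u_j=\sum_kB_{jk}\p_x^2u_k+\cdots .
\]
Along a shock of family $k\ne j$, the $L^1$ norm of $B_{jk}\p_x^2u_k$ is proportional to the length of the shock, which is of order $1/\Kn$. This term is canceled by passing to
\begin{equation}\label{first}
y_j=u_j-\sum_{k\ne j}\frac{B_{jk}}{\lambda_j-\lambda_k}\p_xu_k+\cdots .
\end{equation}
(That only the diagonal part of the viscosity matters at large scales goes back to Kawashima \cite{Ka}.) Inside a shock layer, however, higher terms gain no power of $\Kn$, so no truncation of \eqref{first} suffices. There are three major difficulties.

First, \textit{the corrector must be exact}. We write the conservation laws as $U_t+\mc AU_x=0$, where $\mc A$ is a matrix of nonlocal operators built from the solution itself, and we diagonalize $\mc A$ by Riesz projections. Only commutators with $\p_t$ and $\p_x$ remain. They are antisymmetric in $(U_t,U_x)$ and therefore vanish on every planar wave. This replaces the center manifold decomposition of \cite{BB}.

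Second, \textit{there is no maximum principle and no causality}, since particles also travel upstream. We prove a Kato inequality for the corrected acoustic equations, whose kernels may change sign. It yields analogues of the length, area and transversal estimates of \cite{BB}, the last of which descends from Glimm's potential. Existence comes from a truncated problem with an exponential weight. This weight, and the artificial damping used to define $\mc A$, are borrowed from the Knudsen layer theory of \cite{UYY}.

Third, \textit{the contact family is triple}, and heat and momentum need not diffuse at the same rate. For this family we prove pointwise bounds in stream function coordinates. Its leading self-interaction is too large to be estimated directly, and it cancels because the contact directions are integrable.

\subsubsection*{Notations} We write $p=(t,x)$, $v\cdot\nabla=v_1\p_t+v_2\p_x$, $\br v=(1+|v|^2)^{1/2}$, and $t_\pm=\max\{\pm t,0\}$. The frequency dual to $p$ is $k=(\omega,\xi)$. Total variations of solutions are essential variations.
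\begin{align*}
(\cdot,\cdot),\ \|\cdot\|_\nu\ &:\ \text{the inner product of $L^2_v$, and }\|z\|_\nu^2=(\nu z,z)\\
|z|_n\ &:\ \textstyle\sup_v\br v^n|z(v)|\\
\|z\|\ &:\ \textstyle\sup_v\br v^3\big(\sup_x|z(x,v)|+\mathrm{TV}_x\,z(\cdot,v)\big)\\
z^I\ &:\ \textstyle\int_I|z(t,x-x',v)|\dd x'\ \text{ for an interval }I\\
\|w\|_q\ &:\ \text{the norm of }L^q(\R^2)\\
\Phi\ &:\ \text{the Gaussian mollifier with symbol }e^{-\omega^2-\xi^2}\\
\com AB\ &:\ AB-BA\\
w=\mc O(\mf r)\ &:\ |\p^\gamma w|\le C_\gamma\mf r\ \text{ for every multi-index }\gamma
\end{align*}

\tableofcontents

\section{The steady problem near a supersonic Maxwellian}

\subsection{Formulation}
With $F=M+\sqrt Mf$ and $p=(x_1,x_2)/\Kn$, equation \eqref{Boltzmann} becomes
\begin{equation}\label{eq:f}
v\cdot\nabla f+Lf=\Gamma(f,f),
\end{equation}
where $\Gamma(g,z)=M^{-1/2}Q(\sqrt Mg,\sqrt Mz)$ and $L=-2\Gamma(\sqrt M,\cdot)$. The rescaling does not change $\delta$.

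We use the following classical facts \cite{Gr,Gla}. We have $L=\nu-K$ with $\nu$ comparable to $\br v$. The operator $L$ is self-adjoint, its null space is $\mc N=\operatorname{span}\{1,v,|v|^2\}\sqrt M$, and $(Lz,z)\gtrsim\|(\mathbf I-\mathbf P)z\|_\nu^2$, where $\mathbf P$ projects onto $\mc N$. Both $K$ and its gain part are norm limits, on $L^2_v$ and for $|\cdot|_3$, of operators with bounded compactly supported kernels. Finally $\mathbf P\Gamma=0$, and $\Gamma=\Gamma_+-\Gamma_-$ with positive bilinear operators satisfying $|\Gamma_\pm(g,z)|_2\ls|g|_3|z|_3$.

On $\mc N$ the form $(v_1z,z)$ has eigenvalues $\mf u$ and $\mf u\pm\sqrt{5/3}$, so it is positive. Hence $\mc N$ has a basis $r=(r_1,\dots,r_5)$ with $(v_1r_i,r_l)=\delta_{il}$ and
\[
\big((v_2r_i,r_l)\big)=A:=\operatorname{diag}(\lambda_-,\lambda_0,\lambda_0,\lambda_0,\lambda_+),\qquad\lambda_0=0,\quad\lambda_\pm=\pm(\tfrac35\mf u^2-1)^{-1/2}.
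\]
Let $E_j$, $j\in\{-,0,+\}$, be the spectral projections of $A$. Define the $\R^5$-valued moments
\[
\ms mz=(v_1r,z),\qquad\ms nz=(v_2r,z)-A\ms mz .
\]
Then $\ms n$ vanishes on $\mc N$, and the conservation laws read
\begin{equation}\label{cons}
\p_t\ms mf+\p_x(A\ms m+\ms n)f=0 .
\end{equation}
The viscosity matrix is $B=\ms nL^{-1}\ms n^*$. Its diagonal blocks $B_j$ are positive definite, because multiplication by $v_2-\lambda_jv_1$ is injective.

By the inverse function theorem, for small $a\in\R^5$ there is a unique Maxwellian $M+\sqrt M\mc M(a)$ near $M$ with $\ms m\mc M(a)=a$. With $V(a)=(A\ms m+\ms n)\mc M(a)$, the system \eqref{Euler} is $a_t+V(a)_x=0$. Let $\ell(a)=\mathbf u_2/\mathbf u_1$ be the slope of the flow. We call the three-dimensional level sets of $(\rho\theta,\ell)$ \textit{leaves}. The form of the fluxes in \eqref{Euler} shows that $V(a)-\ell(a)a$ depends only on $(\rho\theta,\ell)$. Therefore
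\begin{equation}\label{leaf}
DV=\ell\ \text{ on the tangent spaces of the leaves.}
\end{equation}
These spaces are thus the spectral subspaces of $DV$ for its eigenvalues near $0$.

\subsection{Weighted $L^\infty$-estimate}

\begin{lemma}\label{lem:linear}
Let $\mf r(p)>0$ be a weight, and suppose that $|s|_2\le\mf r$ and $|z_b|_3\le\mf r(0,\cdot)$. Each of the following problems has a unique solution with $|z|_3\ls\mf r$. The constant depends only on $\mf u$ and on $h$ or $\kappa_1$.
\begin{enumerate}
\item $(v\cdot\nabla+L+h\Phi^2\ms m^*\ms m)z=s$ in $\R^2$, where $0<h<1$ and $|\nabla\log\mf r|\le\alpha_0(h)$.
\item $(v\cdot\nabla+L)z=s$ for $t>0$, with inflow $z_b$, where $0<\kappa_1\le c_0$ and $|\nabla\log\mf r-(\kappa_1,0)|\le c_0\kappa_1$.
\end{enumerate}
Here $\alpha_0(h)$ and $c_0$ are positive. The estimates also hold with $z,s,z_b$ replaced by $z^I,s^I,z_b^I$, uniformly in $I$.
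\end{lemma}

\begin{proof}
\textit{Step 1. $L^2$ theory in the plane.} After a Fourier transform, the energy identity gives
\begin{equation}\label{energy}
\|(\mathbf I-\mathbf P)z\|_\nu^2+h\Phi^2|\ms mz|^2\ls|(s,z)|,
\end{equation}
uniformly in $h$. For $|k|\le1$ this controls $\mathbf Pz$ as well. For $|k|\ge1$ we test the equation with $|k|^{-2}(\omega v_1+\xi v_2)\mathbf Pz$. Since $\mc N$ has finite dimension, $\|(\omega v_1+\xi v_2)\mathbf Pz\|_{L^2_v}\gtrsim|k|\|\mathbf Pz\|_\nu$, and we get
\[
\|\mathbf Pz\|_\nu\ls\|(\mathbf I-\mathbf P)z\|_\nu+h\Phi^2|\ms mz|+\|s\|_{1/\nu}.
\]
Thus $\|z\|_\nu\le C_h\|s\|_{1/\nu}$ for all $k$. The symbol is a compact perturbation of $i(\omega v_1+\xi v_2)+\nu$, so it is invertible. As $|v|\ls\nu$, conjugation by $\mf r$ changes the operator by $O(\sup|\nabla\log\mf r|)$ in these norms. So the problem is uniquely solvable in weighted $L^2$.

\textit{Step 2. $L^2$ theory in the half plane.} Since $(v_1z,z)$ is positive on $\mc N$, we have $\kappa_1(v_1z,z)+(Lz,z)\gtrsim\kappa_1\|z\|_\nu^2$ for small $\kappa_1$. Testing with $\mf r^{-2}z$ gives the weighted estimate, the outgoing boundary term having a good sign. The same holds for convex combinations of $L$ and $\nu$. Existence follows by the method of continuity.

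\textit{Step 3. From $L^2$ to $L^\infty$.} We follow Guo's argument \cite{Guo} in the planar form of \cite{KL}. Decrease $\alpha_0$ and $c_0$. Steps 1 and 2 with the weight $\mf r(p)e^{c|p-p_0|}$ bound the $L^2$ norm of $z$ on the unit ball around $p_0$ by $C\mf r(p_0)$. In particular the damping term in (1) is $O(\mf r)$ and can be included in $s$.

Let $\mc S$ invert $v\cdot\nabla+\nu$ with zero inflow. Iterating Duhamel's formula gives $z=z_0+\mc SK\mc SKz$ with $|z_0|_3\ls\mf r$. In $K\mc SK$, replace $K$ by a bounded compactly supported kernel and restrict the flight time $\tau$ to $[1/N,N]$. The error $K_s$ is as small as we wish, both in weighted $L^2$ and in weighted $L^\infty$. In the main part $K_r$, the change of variables $(v_1,v_2)\mapsto p-\tau(v_1,v_2)$ has Jacobian $\tau^2$, so $|K_rz|_3\ls\mf r$ by the local $L^2$ bound. The Neumann series for $z=(1-\mc SK_s)^{-1}(z_0+\mc SK_rz)$ gives the claim. Uniqueness follows from Steps 1 and 2.

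\textit{Step 4.} Both problems commute with convolution in $x$. Apply the estimate after convolving with a function bounded by $1$ and compactly supported in $I$, and take the supremum over such functions.
\end{proof}

\subsection{A truncated problem}
Let $f^\flat$ be $f$ clipped to the interval $[-\delta_1\br v^{-3},\delta_1\br v^{-3}]$.

\begin{lemma}\label{lem:trunc}
For each $\kappa_1\in(0,c_0]$ there are $\delta_1>0$ and $C_1\ge1$ such that
\[
v\cdot\nabla f+Lf=\Gamma(f^\flat,f^\flat)\quad(t>0),
\]
with inflow $f_b$, has a unique solution with $|f|_3\ls e^{\kappa_1t}$. It depends on $f_b$ in a Lipschitz way in all the norms of Lemma \ref{lem:linear}(2). For $0\le t_0\le t$,
\begin{equation}\label{growth}
\|f(t)\|\le C_1e^{\kappa_1t}\delta,\qquad\|f(t)\|\le C_1e^{\kappa_1(t-t_0)}\|f(t_0)\| .
\end{equation}
\end{lemma}

\begin{proof}
In all these norms the right side has Lipschitz constant $O(\delta_1)$, so we may use the contraction principle. Comparing $f$ with $0$ and with its translates in $x$, and letting $I\uparrow\R$, gives the first bound. The second is the same estimate in the half plane $t>t_0$.
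\end{proof}

Our task is to show that the clipping never acts.

\section{Wave decomposition with Viscosity-canceling corrector}

\subsection{The corrector}
Let $g(p,v)$ have $\sup_p|g|_3$ small. By a Neumann series,
\[
\mc G[g]=\big(v\cdot\nabla+L-2\Gamma(g,\cdot)+h\Phi^2\ms m^*\ms m\big)^{-1}
\]
satisfies the estimates of Lemma \ref{lem:linear}(1). On $\R^5$-valued functions of $p$ define
\begin{equation}\label{def:A}
\begin{gathered}
\mc K=h\mc G\ms m^*\Phi,\qquad\mc J=\Phi\ms m\mc K,\qquad\mc C=-h\p_x(1-\p_x^2)^{-1},\\
\mc A=A+\Phi\ms n\mc K+\mc C(1-\mc J).
\end{gathered}
\end{equation}
If a bounded $z$ solves \eqref{eq:f} linearized at $g$, and $u=\Phi\ms mz$, then $z=\mc Ku$, $u=\mc Ju$ and $u_t+\p_x\mc Au=0$. So the last term of $\mc A$ vanishes on solutions. Its role is to damp high frequencies in this reduced equation.

We call an operator \textit{smoothing} if its kernel and all derivatives of the kernel are $O(e^{-c|p-q|})$ for some $c>0$. We call it \textit{regular} if it is the sum of a smoothing operator and a convolution with a measure having an exponential moment. Regular operators form an algebra, in which the smoothing ones are an ideal. A multiplier that is analytic and rapidly decreasing in a tube around $\R^2$ is smoothing. So is $\mc A-A-\mc C$, which has a factor $\Phi$ on each side.

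\begin{proposition}\label{prop:corr}
Fix $h$ small. For small $g$ there are real regular operators $\mc L[g]$, $\mc R=\mc L^{-1}$ and $\Lambda=\operatorname{diag}(\Lambda_-,\Lambda_0,\Lambda_+)$ with
\begin{equation}\label{diag}
\mc L\mc A=\Lambda\mc L .
\end{equation}
Let $\mc T$ be a product of at most three of them and a constant matrix. There is $\alpha>0$ such that the following hold.
\begin{enumerate}
\item The map $g\mapsto\mc T[g]$ commutes with translations. The kernels of $\mc T$ and $\mc K$ decay at the rate $100\alpha\le\alpha_0$. If $|g_i|_3\le\mf r_i$ and $|\nabla\log\mf r_i|\le20\alpha$, then for $n=1,2$ the kernel of $D^n\mc T[g](g_1,\dots,g_n)$ is
\[
\mc O\big(\mf r_1(p)\cdots\mf r_n(p)e^{-20\alpha|p-q|}\big).
\]
For $n=1$ it suffices that $|g_1^I|_3\le\mf r_1$ with $I=[-1,1]$.
\item The symbol $\Lambda_j^0$ of $\Lambda_j[0]$ is analytic in a tube, where $\Lambda_j^0$ and $\xi(\Lambda_j^0-\lambda_j)$ are bounded, and
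\begin{equation}\label{symbol}
\Lambda_j^0=\lambda_j-i\xi B_j+O(|k|^2).
\end{equation}
Moreover $\sigma_j=i\omega+i\xi\Lambda_j^0$ has a bounded inverse for real $k$ outside any neighborhood of $0$.
\item Let $\ms T(a)$ be the matrix by which $\mc T[\mc M(a)]$ acts on constants. For $\mc T=\Lambda_0$ it equals $\ell(a)$. For $\mc T=\mc L$, the restriction of the form $\ms T(a)\dd a$ to a leaf is $E_0\dd a$. For $\mc T=\mc R$, the matrix $\ms R(a)$ maps the range of $E_0$ onto the tangent space of the leaf.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1. Construction.} For $g=0$, \eqref{energy} with $s=h\Phi\ms m^*u$ gives $|\mc J(k)|\ls1$ and $|\ms n\mc K(k)|\ls\sqrt h$. Hence $|\mc A[0](k)-A|\ls\sqrt h$ for real $k$. By Lemma \ref{lem:linear} these symbols extend analytically to a tube, and the bound persists in a thinner one.

Let $\mu$ lie outside the discs of radius $\lambda_+/3$ around $\lambda_-,\lambda_0,\lambda_+$. Then $(\mu-A-\mc C)^{-1}$ is regular by a Neumann series, and $(\mu-\mc A[0])^{-1}$ differs from it by a smoothing multiplier. Since $\mc A[g]-\mc A[0]$ is small and smoothing, a second Neumann series gives the same for $(\mu-\mc A[g])^{-1}$. Let $\Pi_j$ be the Riesz projections of $\mc A[g]$ for the three discs, and set
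\[
\mc L=\sum_jE_j\Pi_j .
\]
The operator $\mc L-1$ is smoothing, and the symbol of $\mc L[0]-1$ is $O(\sqrt h)$. So $\mc L$ is invertible by the same argument. Since $\mc L\Pi_j=E_j\mc L$, the operator $\Lambda=\mc L\mc A\mc L^{-1}$ commutes with each $E_j$. Also $\Lambda-A-\mc C$ is smoothing.

\textit{Step 2. Proof of (1).} We have $D\mc K(g_1)=2\mc G\Gamma(g_1,\mc K\,\cdot)$, and similarly for $D^2\mc K$. Lemma \ref{lem:linear} gives the stated bounds for $D^n\mc A$, the left factor $\Phi$ turning local $L^1$ bounds into pointwise ones. The derivatives of $\mc T$ are finite sums of contour integrals of products of these with regular operators.

\textit{Step 3. Proof of (2).} Expand $z=\mc K[0](k)u=r\cdot u+z_1+O(|k|^2)$. Testing the equation of $z_1$ with $r$ gives $h\ms mz_1=-i(\omega+\xi A)u$, and then $Lz_1=-i\xi\ms n^*u$. So $\mc J=1+O(|k|)$ and $\mc A[0]=A-i\xi B+O(|k|^2)$. Conjugation by $\mc L[0]=1+O(|k|)$ does not change the diagonal blocks to first order. This proves \eqref{symbol}.

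Testing the equation of $\mc K[0]$ with $\Phi r$ gives $(i\omega+i\xi A+h\Phi^2)\mc J+i\xi\Phi\ms n\mc K=h\Phi^2$. Therefore
\[
i\omega+i\xi\mc A[0]=\Big(i\omega+i\xi A+h\Phi^2+\frac{h\xi^2}{1+\xi^2}\Big)(1-\mc J).
\]
The first factor is diagonal with entries bounded away from zero, and $\mc J\to0$ at infinity. If $\mc Ju=u$, then $z=\mc Ku$ solves $(i\omega v_1+i\xi v_2+L)z=0$. This forces $z\in\mc N$ and then $z=0$, unless $k=0$.

\textit{Step 4. Proof of (3).} Differentiating $L\mc M=\Gamma(\mc M,\mc M)$ shows that $\mc K[\mc M(a)]$ acts on constants as $D\mc M(a)$. So $\mc A[\mc M(a)]$ acts on them as $DV(a)$, and the claims follow from \eqref{leaf}.
\end{proof}

The first-order term of $\mc L[0]$ is the corrector in \eqref{first}.

\subsection{Localization of the solution}\label{sec:loc}
Until the end of Section \ref{sec:tv}, $f$ solves \eqref{eq:f} for $0\le t\le T_*$, where $T_*\ge6$. We assume that $|f_x|_3$ is bounded and that
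\begin{equation}\label{apriori}
\|f(t)\|\le X\ \text{ on }[0,T_*],\qquad\|f(t)\|\le\delta_*\le X\ \text{ on }[0,3].
\end{equation}
After $h$ and $\alpha$, we will choose small constants $\e$, $\kappa$ and an upper bound for $X$, in this order. No constant depends on $T_*$ or on $\sup|f_x|_3$. Constants denoted by $C_*$ are also independent of $\e$ and $\kappa$.

Fix a smooth $\chi_0$ increasing from $0$ to $1$ on $[1,2]$. For $T\in[6,T_*]$ let $\chi(t)=\chi_0(t)\chi_0(T-t)$ and $\bar f=\chi f$. From now on all operators are evaluated at $g=\bar f$. Put
\[
U=\Phi\ms m\bar f,\qquad u=U_x,\qquad\hat u=-\mc Au,\qquad y=\mc Lu,\qquad\hat y=\mc L\hat u=-\Lambda y .
\]
The blocks $y_-,y_0,y_+$ of $y$ are the corrected waves. Directly from \eqref{apriori},
\begin{equation}\label{basic}
\|\p^\gamma y(t)\|_{L^1_x\cap L^\infty_x}\le C_\gamma Xe^{-2\alpha\operatorname{dist}(t,[0,T])}.
\end{equation}
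We use the envelopes
\[
[w]=e^{-\alpha|\cdot|}*|w|,\qquad\mf e(t)=\delta_*e^{-\alpha t_+}+Xe^{-\alpha(T-t)_+},\qquad\mf n=[y]+\mf e .
\]
A \textit{majorant} is a function $\mf r\ge0$ with $|\nabla\mf r|\le4\alpha\mf r$. Sums of products of at most four envelopes are majorants. The operators of Proposition \ref{prop:corr} preserve bounds by majorants.

\begin{lemma}\label{lem:loc}
Let $I=[-1,1]$. We have
\begin{equation}\label{grad}
\bar f_x=\mc K\mc Ry+s_1,\qquad\bar f_t=\mc K\mc R\hat y+s_2,\qquad|s_1^\R|_3+|s_2^I|_3\ls\mf e .
\end{equation}
There is a majorant $\mf b$ with $\|\mf b(t)\|_{L^1_x}\ls\delta_*e^{-\alpha|t|}+Xe^{-\alpha|t-T|}$ such that $u_t-\hat u_x=\mc O(\mf b)$. Moreover
\begin{equation}\label{relax}
|\nabla U|+|\bar f-\mc M(U)|_3\ls\mf n,
\end{equation}
\begin{equation}\label{comm}
\com{\p_t}{\mc T}w,\ \com{\p_x}{\mc T}w=\mc O(\mf n[w]),\qquad\mc T1=\ms T(U)+O(\mf n).
\end{equation}
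\end{lemma}

\begin{proof}
We first bound $f_t$ for $1\le t\le T_*-1$. Let $D_\tau$ be a difference quotient in $t$, and let $\chi_1$ be a cutoff supported within distance $1$ of the given time. Then $z=\chi_1D_\tau f$ satisfies
\[
z=\mc G[g](\chi_1'v_1D_\tau f)+\mc K[g]\Phi\ms mz,
\]
where $g$ is the mean of $f$ and its translate on the support of $\chi_1$. Equation \eqref{eq:f} controls $v_1f_t$, and hence both terms. So $|f_t|_3$ is bounded, and $|f_t^I|_3\ls\sup_{|t'-t|\le1}\|f(t')\|$.

The function $\bar f$ solves \eqref{eq:f} in $\R^2$ with the extra source $s_0=\chi'v_1f+(\chi-\chi^2)\Gamma(f,f)$, which is supported in two unit strips. Differentiating gives
\[
\bar f_x=\mc Ku+\mc G\p_xs_0,\qquad\bar f_t=\mc KU_t+\mc G\p_ts_0 .
\]
Set $s_1=\mc G\p_xs_0$. Then $(1-\mc J)u=\Phi\ms ms_1$, and the conservation laws give
\[
U_t-\hat u=\mc C\Phi\ms ms_1-\Phi\ms ns_1+\Phi(r,s_0).
\]
Lemma \ref{lem:linear} now yields \eqref{grad}. Taking $\p_x$ of the last identity gives the bound on $u_t-\hat u_x$, with $\mf b=[\ms ms_1]+[\ms ns_1]+[(r,\p_xs_0)]$.

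Applying $\Phi\ms m$ to \eqref{grad} gives $|\nabla U|\ls\mf n$. Next,
\[
\bar f-\mc M(U)=\mc G\big[\tfrac12(\bar f+\mc M(U))\big]\big(s_0-v\cdot\nabla\mc M(U)+h\ms m^*\Phi(U-\Phi U)\big),
\]
which proves \eqref{relax}.

Translation covariance gives $\com{\p_i}{\mc T}=D\mc T(\p_i\bar f)$, so the first part of \eqref{comm} follows from \eqref{grad}. Finally, \eqref{relax} implies
\begin{equation}\label{freeze}
|\bar f(q)-\mc M(U(p))|_3\ls e^{2\alpha|p-q|}\mf n(p).
\end{equation}
The second part follows from the mean value theorem and Proposition \ref{prop:corr}(1).
\end{proof}

\subsection{Equations of the corrected waves}
Let $N_n=[\nabla^ny_0]$ and
\[
\mc W_\pm(p)=\iint e^{-\alpha|p-q|-\alpha|p-q'|}\,|\hat y_\pm(q)y_\pm(q')-y_\pm(q)\hat y_\pm(q')|\dd q\dd q' .
\]
Define the majorants
\begin{equation}\label{def:q}
\begin{split}
\mf q={}&\mf e([y]+N_1)+[y_+][y_-]+([y_+]+[y_-])(N_0+N_1)\\
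&+\mc W_++\mc W_-+N_0N_2+N_1^2+N_0^4,\qquad\qquad\mf s=\mf b+\mf q .
\end{split}
\end{equation}

\begin{proposition}\label{prop:source}
For $n=0,1,2$ and $\p_i\in\{\p_t,\p_x\}$,
\begin{gather}
(\p_t+\p_x\Lambda_\pm)\Lambda_\pm^ny_\pm=\mc O(\mf s),\qquad(\p_t+\p_x\Lambda_0)y_0=\mc O(\mf s),\label{waves}\\
\com{\p_i}{\Lambda_0}y_0=\mc O(\mf s+N_0N_1+N_0^3).\label{comm0}
\end{gather}
\end{proposition}

\begin{proof}
\textit{Step 1. The antisymmetric structure.} Let $\mc T$ be $E_\pm\Lambda^n\mc L$ or $E_0\mc L$, and set
\[
\ms b(w,w')=D\mc T(\mc K\mc Rw)\mc Rw' .
\]
This bilinear operator has a kernel that is $\mc O(e^{-10\alpha|p-q|-10\alpha|p-q'|})$. By \eqref{diag}, the left sides of \eqref{waves} equal $\p_t\mc Tu-\p_x\mc T\hat u$. By Lemma \ref{lem:loc}, this is
\[
\mc T(u_t-\hat u_x)+D\mc T(\bar f_t)u-D\mc T(\bar f_x)\hat u=\ms b(\hat y,y)-\ms b(y,\hat y)+\mc O(\mf b+\mf e[y]).
\]
Split both arguments into blocks. Two different blocks contribute $\mc O([y_j][y_l])$. Two equal acoustic blocks contribute $\mc O(\mc W_\pm)$, since they are scalar. It remains to treat two contact blocks.

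\textit{Step 2. Freezing the coefficients.} Fix $p$ and put $a=U(p)$. Let $[w]'$ be the envelope at $p$ with the rate $10\alpha$ in place of $\alpha$. The weighted Poincar\'e inequality gives $[w-\Phi w(p)]'\ls[\nabla w]'$. We use it to replace $w,w'$ by constants, and we use \eqref{freeze} to replace $\bar f$ by $\mc M(a)$. Since $\mc K[\mc M(a)]1=D\mc M(a)$, we obtain at $p$
\begin{equation}\label{expand}
\ms b(w,w')=D\ms T(a)(\ms R\Phi w)\,\ms R\Phi w'+O\big([\nabla w]'[w']'+[w]'[\nabla w']'+\mf n[w]'[w']'\big).
\end{equation}
Derivatives of $\ms b$ are the forms attached to $\p^\gamma\mc T$, for which $\ms T=0$. So the bounds below also hold for derivatives. In the same way, $w^p:=(\ell(a)-\Lambda_0)w$ satisfies
\begin{equation}\label{wp}
[w^p]'\ls[\nabla w]+\mf n[w]\quad\text{at }p .
\end{equation}

\textit{Step 3. Proof of \eqref{comm0}.} Insert \eqref{grad} in $D\Lambda_0(\p_i\bar f)y_0$. The acoustic blocks and $s_1,s_2$ contribute $\mc O(\mf s)$. To the contact block apply \eqref{expand} with $\mc T=\Lambda_0$, $w\in\{y_0,\hat y_0\}$ and $w'=y_0$, omitting the last factor $\mc R$. The main term vanishes because $\ms T=\ell$ is constant on leaves. By \eqref{comm} the error is $O(N_0N_1+\mf nN_0^2)$. This proves \eqref{comm0}.

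\textit{Step 4. Two contact blocks.} By antisymmetry,
\[
\ms b(\hat y_0,y_0)-\ms b(y_0,\hat y_0)=\ms b(y_0^p,y_0)-\ms b(y_0,y_0^p).
\]
The main terms from \eqref{expand} combine into the exterior derivative of $\ms T(a)\dd a$, evaluated on two vectors tangent to a leaf. By Proposition \ref{prop:corr}(3), this form restricts to $E_0\dd a$ or to $0$ on the leaf. So the main terms cancel.

Since $\p_i(y_0^p)=(\p_iy_0)^p-\com{\p_i}{\Lambda_0}y_0$, estimates \eqref{wp} and \eqref{comm0} give
\[
[y_0^p]'\ls N_1+\mf nN_0,\qquad[\nabla y_0^p]'\ls N_2+\mf nN_1+\mf s+N_0^3 .
\]
The error is $O\big(N_0[\nabla y_0^p]'+(N_1+\mf nN_0)[y_0^p]'\big)$. This is $O(\mf s)$, because $\mf n\ls N_0+[y_+]+[y_-]+\mf e$ and $N_0^2N_1\le N_0^4+N_1^2$.
\end{proof}

\subsection{Comparison with the heat equation}
For the block $j$ let $b_j=\|B_j\|$, and introduce the parabolic variables
\[
(t',x')=(b_j\e^2t,\ \e(x-\lambda_jt)).
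\]
Let $\zeta=e^{-(|t'|+|x'|)/8}$. Convolutions with powers of $\zeta$ are taken in these variables. Let $G_j$ be the kernel of $(1+\p_{t'}-b_j^{-1}B_j\p_{x'}^2)^{-4}$. It satisfies $|G_j|\ls\zeta^2$. For $j=\pm$ it is nonnegative, and continuous and positive for $t'>0$.

\begin{lemma}\label{lem:filter}
There is a real multiplier $\mc F_j$ with $\mc F_j(0)=4/(b_j\e^2)$ such that the kernel of
\[
\mc P_j=1-\mc F_j(\p_t+\p_x\Lambda_j)
\]
differs from $G_j$ by at most $C_*\e\zeta^2$ in the parabolic variables.

Suppose that $(\p_t+\p_x\Lambda_j)w=\mc O(\mf r)$ for a majorant $\mf r$. Then $|w-\mc P_jw|\ls\zeta^2*\mf r$. Let $m$ be a fixed multiplier, analytic and of polynomial growth in a tube, which vanishes at $0$ to order $n\le2$. Then
\begin{align}
|mw|&\le C_*\e^n\zeta^2*|w|+C\zeta^2*\mf r,\label{m1}\\
|mw|&\le C_*\e^{n-1}\zeta^2*|w_x|+C\zeta^2*(\mf r+\mf n[w])\qquad(n\ge1).\label{m2}
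\end{align}
\end{lemma}

\begin{proof}
Drop $j$ and let $\sigma^\sharp(k)=\sigma(-k)^T$, which is the adjoint of $\sigma$ for real $k$. By Proposition \ref{prop:corr}(2), $\Phi+\sigma^\sharp\sigma\gtrsim1+|\sigma|^2$ for real $k$, and $\nabla\sigma$ is bounded in a tube. So
\[
\Theta=\Phi(\Phi+\sigma^\sharp\sigma)^{-1},\qquad\mc F^0=(\Phi+\sigma^\sharp\sigma)^{-1}\sigma^\sharp
\]
are bounded and analytic in a tube independent of $\e$. There $\Theta$ has Gaussian decay, and $1-\Theta=\mc F^0\sigma$. Put $S=(1+\sigma/b\e^2)^{-1}$ and
\[
\mc F=\mc F^0+(b\e^2)^{-1}\Theta(S+S^2+S^3+S^4).
\]
Then $1-\mc F\sigma=\Theta S^4$.

Let $(\omega',\xi')$ be dual to $(t',x')$, with imaginary parts at most $1/4$ in size. Put $d=1+|\omega'|+|\xi'|^2$. Then $|k|\ls\e d$, and $S_\infty=(1+i\omega'+\xi'^2B/b)^{-1}$ is $O(d^{-1})$. For $|k|$ below a small fixed constant, \eqref{symbol} gives $S^{-1}=S_\infty^{-1}+O(|k|d)$. Hence
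\[
|\Theta S^4-S_\infty^4|\le C_*\e d^{-3},\qquad|m\Theta S^4|\le C_*\e^nd^{n-4}.
\]
The function $d^{-2}$ is integrable. For larger $|k|$ we have $|S|\le C_*\e^2$ and $d\gtrsim\e^{-2}$, so this region contributes $O(\e^5)$ to both integrals in $(\omega',\xi')$. Shifting contours, the kernel of $\Theta S^4$ is $G+O(\e\zeta^2)$, and that of $m\Theta S^4$ is at most $C_*\e^n\zeta^2$.

The same shift shows that $m\mc F(1-\Delta)^{-N}$ has a kernel bounded by $C\zeta^2$ for large $N$. So $m\mc F$ maps $\mc O(\mf r)$ into $O(\zeta^2*\mf r)$. Let $\Lambda^1=\Lambda-\Lambda[0]$, which is smoothing of size $X$. Then $\mc P=\Theta S^4-\mc F\p_x\Lambda^1$, and
\[
mw=m\Theta S^4w-m\mc F\p_x\Lambda^1w+m\mc F\,\mc O(\mf r).
\]
For $X$ small this proves everything except \eqref{m2}.

For \eqref{m2}, write $m=m_1\p_t+m_2\p_x$ in the first term, with $m_i$ vanishing to order $n-1$. By \eqref{comm} we have $\p_x\Lambda^1w=\mc O(X[w_x]+\mf n[w])$, and
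\begin{equation}\label{wt}
w_t=-\Lambda w_x+O(\mf r+\mf n[w]).
\end{equation}
Inserting these two relations gives \eqref{m2}.
\end{proof}

\section{Total variation of the corrected waves}\label{sec:tv}

\subsection{A Kato inequality for acoustic waves}
For $j=\pm$ let $\mc D=(\lambda_j-\Lambda_j)/(b_j\e)$. In the next lemma, the negative part of the kernel of $\mc P_j$ is compensated by the dissipation caused by changes in the direction of $(z,\mc Dz)$.

\begin{lemma}\label{lem:kato}
Let $z$ take values in $\R$ or $\R^2$, with all derivatives bounded and integrable. Suppose that $Z=(z,\mc Dz)$ satisfies $(\p_t+\p_x\Lambda_j)Z=\mc O(\mf r)$ for a majorant $\mf r$. Let $\varphi>0$ have all derivatives bounded, and $|\nabla\varphi|\ls\kappa\varphi$. If $\e$ and then $\kappa$ are small,
\begin{equation}\label{kato}
-\int|Z|\,(\p_t+\Lambda_j^*\p_x)\mc F_j^*\varphi\le C\int\varphi\,\mf r .
\end{equation}
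If $|\mc Dz(p_0)|\ge|z(p_0)|$ at some point $p_0$, one may add $c\,\varphi(p_0)(\zeta*|Z|)(p_0)$ to the left side.
\end{lemma}

\begin{proof}
We use the parabolic variables and drop the primes and $j$. Put $\eta=C_*\e$ and $\mf r_1=C\zeta*\mf r$ with $C$ large. The other implied constants in this proof do not depend on $\e$. Assume $Z\not\equiv0$, write $Z=|Z|\mathbf e$ with $|\mathbf e|=1$, and define
\begin{gather*}
\varrho=\zeta*|Z|,\qquad\vartheta=(\vartheta_1,\vartheta_2)=\frac{\zeta*Z}{\varrho},\\
\beta(p)=\int\zeta(p-q)|Z(q)||\mathbf e(q)-\vartheta(p)|^2\dd q=\varrho(1-|\vartheta|^2),\\
D(p)=\int G(p-q)|Z(q)||\mathbf e(q)-\mathbf e(p)|^2\dd q .
\end{gather*}
Since $|\p_i\zeta|\le\zeta/8$, we have $|\p_i\varrho|\le\varrho/8$ and $\varrho|\nabla\vartheta|^2\ls\beta$. Apply \eqref{m1} with $m=\Lambda^0-\lambda+i\xi B$, and use the equation of $z$. This gives
\begin{equation}\label{rel}
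\p_x(\varrho\vartheta_1)=\varrho\vartheta_2+O(\eta\varrho+\mf r_1),\qquad\p_t(\varrho\vartheta_1)=\p_x(\varrho\vartheta_2)+O(\mf r_1).
\end{equation}
We fix small absolute constants $\gamma\ll\varsigma\ll1$, and assume $\eta\le\gamma$ and $|\nabla\varphi|\le\varsigma\varphi/100$. Let $\varrho_s=\varrho\mathbf 1_{\{|\nabla\varrho|>\varsigma\varrho\}}$ be the steep part of $\varrho$.

\textit{Step 1. A Hardy inequality.} On the set $\Omega=\{\beta+\mf r_1\le\gamma^2\varrho\}$, with $l=\varrho_x/\varrho$, relations \eqref{rel} give
\begin{equation}\label{good}
\vartheta_2=l\vartheta_1+O(\gamma),\qquad|\vartheta_1|^2\ge\tfrac9{10},\qquad\varrho_t/\varrho=l^2+O(\gamma).
\end{equation}
Let $\varpi=\vartheta_1\cdot\vartheta_2$ and $\pi=(|\varpi|-\varsigma/4)_+$. On $\Omega$ we have $\pi\ge\varsigma/4$ where $\varrho_s>0$, and $l\operatorname{sgn}\varpi\ge\varsigma/8$ where $\pi>0$. Outside $\Omega$ we have $\varrho\ls\beta+\mf r_1$. Integrating by parts,
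\begin{align*}
\frac\varsigma8\int\varphi\varrho\pi^2&\le\int\varphi\varrho_x\pi^2\operatorname{sgn}\varpi+C\int\varphi(\beta+\mf r_1)\\
&\le\frac\varsigma{100}\int\varphi\varrho\pi^2+C\int\varphi\varrho\pi|\vartheta_x|+C\int\varphi(\beta+\mf r_1).
\end{align*}
By Cauchy-Schwarz,
\begin{equation}\label{hardy}
\int\varphi\varrho_s\ls\int\varphi(\beta+\mf r_1).
\end{equation}

\textit{Step 2. A Poincar\'e inequality.} Fix a large $R$. Given $p$, let $p_R=p+(R+1,0)$, $\mathbf c=\mathbf e(p_R)$, and
\[
\beta_p(q)=\int\zeta(q-q')|Z(q')||\mathbf e(q')-\mathbf c|^2\dd q'=\beta(q)+\varrho(q)|\vartheta(q)-\mathbf c|^2 .
\]
As $G(p_R-\cdot)$ is bounded below on the ball of radius $R$ around $p$,
\[
\beta_p(p)\le C_RD(p_R)+C\int_{|q-p|>R-1}\zeta(p-q)\beta_p(q)\dd q .
\]
The function $Y=\varrho|\vartheta-\mathbf c|^2$ satisfies $|\nabla Y|\le2\varsigma Y+C(\beta+\varrho_s)$. Gronwall's lemma on the segment $[p,q]$ gives
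\[
\beta_p(q)\le\beta(q)+e^{2\varsigma|p-q|}\Big(\beta_p(p)+C\int_{[p,q]}(\beta+\varrho_s)\Big).
\]
We insert this and integrate against $\varphi(p)$. The tail is at most $o(1)\int\varphi(\beta_p(p)+\beta+\varrho_s)$ as $R\to\infty$. Since $\beta(p)\le\beta_p(p)$, \eqref{hardy} allows us to absorb it. Hence
\begin{equation}\label{poincare}
\int\varphi(\beta+\varrho_s)\ls\int\varphi(D+\mf r_1).
\end{equation}

\textit{Step 3. A lower bound for the local mass.} With $a=1/8$,
\[
4a^2|Z|=(a^2-\p_t^2)(a^2-\p_x^2)\varrho .
\]
Convolve this with a fixed smooth nonnegative bump compactly supported in $t>0$, which is $\ls G$. In each term with derivatives, leave one derivative on $\varrho$. Since $|\nabla\varrho|\le\varsigma\varrho+\varrho_s$ and $\varsigma$ is small,
\begin{equation}\label{harnack}
\varrho\ls G*|Z|+\zeta*\varrho_s .
\end{equation}
Also $(G*|Z|)|\vartheta-\mathbf e|^2\ls D+\beta$. Therefore
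\[
D'(p):=\int\zeta(p-q)|Z(q)||\mathbf e(q)-\mathbf e(p)|^2\dd q=\beta+\varrho|\vartheta-\mathbf e|^2\ls D+\beta+\zeta*\varrho_s .
\]

\textit{Step 4. Conclusion.} Let $P$ be the kernel of $\mc P$. Taking the scalar product of $Z=\mc PZ+O(\mf r_1)$ with $\mathbf e(p)$ gives
\begin{align*}
\mc P|Z|-|Z|&=\frac12\int P(p,q)|Z(q)||\mathbf e(q)-\mathbf e(p)|^2\dd q+O(\mf r_1)\\
&\ge\frac12(D-\eta D')-C\mf r_1 .
\end{align*}
For small $\eta$, Step 3 and \eqref{poincare} yield
\begin{equation}\label{kato2}
\int\varphi(|Z|-\mc P|Z|)+c\int\varphi(\beta+\varrho_s)\le C\int\varphi\,\mf r_1 .
\end{equation}
This implies \eqref{kato}, since $1-\mc P^*=-(\p_t+\Lambda^*\p_x)\mc F^*$ in the original variables.

Finally, let $\mf d=\beta+\mf r_1+\zeta*\varrho_s$. If $\mf d\le\gamma^2\varrho$ at a point, then there $G*|Z|\gtrsim\varrho$ by \eqref{harnack}, and $Z=(G*|Z|)\vartheta+O(\gamma\varrho)$. By \eqref{good} this forces $|\mc Dz|<|z|$. Hence $\varrho(p_0)\ls\mf d(p_0)$. The function $\beta$ is the minimum over $\mathbf c$ of $\zeta*(|Z||\mathbf e-\mathbf c|^2)$, so $\log\mf d$ is Lipschitz. Thus $\varphi(p_0)\mf d(p_0)\ls\int\varphi\,\mf d$, and \eqref{kato2} gives the last claim.
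\end{proof}

We apply the lemma to slowly varying weights. Suppose that $|\nabla\mf r|\ls\kappa\mf r$, $w=\mc O(\mf r)$ and $\nabla w=\mc O(\kappa\mf r)$. For $X\le\kappa$, the kernel bounds above give
\begin{equation}\label{slow}
\mc F_j^*w=\mc F_j(0)w+\mc O(\kappa\mf r),\qquad\Lambda_j^*w=\lambda_jw+\mc O(\kappa\mf r),
\end{equation}
with constants independent of $\kappa$.

\begin{proposition}\label{prop:acoustic}
For every $t_0\in\R$,
\begin{gather}
\int e^{-\kappa|t-t_0|}|y_\pm|\ls\int e^{-\kappa(t-t_0)_+}\mf s,\label{length}\\
\int\big([y_+][y_-]+\mc W_++\mc W_-\big)\ls X\|\mf s\|_1 .\label{bilinear}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{waves}, Lemma \ref{lem:kato} applies to $Z_\pm=(y_\pm,\mc Dy_\pm)$ with $\mf r=\mf s$.

\textit{Step 1. Length.} Take $\varphi=(1+e^{\kappa(t-t_0)})^{-1}$. By \eqref{slow}, $-\p_t\mc F_\pm^*\varphi\gtrsim|\varphi'|$. This gives \eqref{length}.

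\textit{Step 2. Transversal interaction.} In this step and the next, $p'=(t',x')$ is a second point, and primed operators act in $p'$. Let
\[
\phi(p,p')=\operatorname{sech}(\kappa(t-t'))\,\big(2-\tanh(\kappa(x-x'))\big),\qquad\tilde\phi=\mc F_+^*\mc F_-'^*\phi .
\]
Apply \eqref{kato} to $Z_+$ with the weight $\mc F_-'^*\phi(\cdot,p')$, which is admissible by \eqref{slow}. Multiply by $|Z_-(p')|$ and integrate in $p'$. Do the same with the roles exchanged, and add. As $\tilde\phi$ depends only on $p-p'$, the $t$-derivatives cancel. By \eqref{basic},
\[
-\iint|Z_+(p)||Z_-(p')|\,(\Lambda_+^*-\Lambda_-'^*)\p_x\tilde\phi\ls X\|\mf s\|_1 .
\]
By \eqref{slow}, $-(\Lambda_+^*-\Lambda_-'^*)\p_x\tilde\phi\gtrsim|\p_x\phi|$. Since $\kappa\ll\alpha$, this bounds $\int[y_+][y_-]$.

\textit{Step 3. Area.} Fix $j=\pm$, and let $Y_0=(y_j,\mc Dy_j)$ and $Y_1=(\mc Dy_j,\mc D^2y_j)$. For fixed $p'$ consider
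\[
z(p)=y_j(p)Y_1(p')-\mc Dy_j(p)Y_0(p')\in\R^2 .
\]
The corresponding $Z$ is the matrix
\[
\mathbf K(p,p')=Y_0(p)\otimes Y_1(p')-Y_1(p)\otimes Y_0(p').
\]
Its source is $\mc O(\mf s(p))(|Y_0|+|Y_1|)(p')$. Since $\mathbf K(p',p)=-\mathbf K(p,p')^T$, the norm $|\mathbf K|$ is symmetric, and the two rows of $\mathbf K(p',p')$ have equal length.

Let $\phi=\operatorname{sech}(\kappa(t-t'))$. Apply Lemma \ref{lem:kato} with $p_0=p'$ and the weight $\mc F_j'^*\phi$, and integrate in $p'$. The function $\p_t\mc F_j^*\mc F_j'^*\phi$ is odd in $t-t'$, so the transport term vanishes. We are left with
\[
\iint\zeta(p-p')|\mathbf K(p,p')|\ls X\|\mf s\|_1 .
\]
The first entry of $\mathbf K$ is a fixed multiple of the expression in $\mc W_j$, and $\zeta$ decays more slowly than $e^{-\alpha|\cdot|/2}$. This bounds $\int\mc W_j$.
\end{proof}

\subsection{Pointwise bounds for contact waves}
Let
\[
\mf g(t,x)=\br t^{-1/2}\br{x/\br t^{1/2}}^{-3}e^{-t_-/32}.
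\]
We have $\mf g\in L^4$ and $\zeta*\mf g^n\ls\mf g^n$ for $n=1,2$. Let $H$ be the fundamental solution of $\p_t-B'\p_x^2$, where $B'=B_0/b_0$. Then $|H|*\zeta\ls\mf g$ and $|H_x|*\zeta\ls\mf g^2$. We use the classical fact that $\mc Z=H_{xx}*$ is bounded on $L^q(\R^2)$ for $1<q<\infty$ \cite[Chapter IV]{LSU}. In the next lemma, $\zeta=e^{-(|t|+|x|)/8}$.

\begin{lemma}\label{lem:green}
There is $\eta>0$, depending only on $B'$, with the following property. Let $w\in W^{2,1}\cap W^{2,\infty}$ and $J\in L^2$ satisfy $w_t-B'w_{xx}=J_x+S$, where
\[
|S|\le\zeta*\mf m,\qquad|J|\le\eta\,\zeta*|w_x|+\mf g^2*\mf m,\qquad0\le\mf m\in L^1 .
\]
Then $|w|\ls\mf g*\mf m$ and $\|w_x\|_2\ls\|\mf m\|_1$.
\end{lemma}

\begin{proof}
We have $w=H*S+H_x*J$ and $w_x=H_x*S+\mc ZJ$. So $|J|\le\eta\zeta*|\mc ZJ|+C\mf g^2*\mf m$, which gives the $L^2$ bound. We can write this inequality as an equation
\[
J=\mc B\mc ZJ+\int J^0_q\,\mf m(q)\dd q,\qquad|J_q^0|\ls\mf g^2(\cdot-q),
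\]
where $\mc B$ is a linear operator with $|\mc Bw'|\le\eta\zeta*|w'|$ for all $w'$. The operator $1-\mc B\mc Z$ is invertible on $L^2$. By superposition and translation, it suffices to show that $|H_x|*|J|\ls\mf g$ when $J=(1-\mc B\mc Z)^{-1}J^0$ and $|J^0|\le\mf g^2$.

For $R^2\ge32$ put $W=e^{-t/R^2}\br{x/R}^3$ and
\[
\|J\|_{(R)}=R^{-1/4}\|WJ\|_{4/3}+R^{-3/4}\|\br tWJ\|_4 .
\]
Direct integration gives $\|\mf g^2\|_{(R)}\ls1$. Convolution with $\zeta$ is bounded in this norm, uniformly in $R$. We claim that $\mc Z$ is too.

By scaling, the $L^q$ norm of $W\mc ZW^{-1}$ does not depend on $R$, so take $R=1$. The operator $e^{-t}\mc Ze^t$ differs from $\mc Z$ by $-\mc Z(1+\p_t-B'\p_x^2)^{-1}$, so it is bounded. Conjugating by $\br x^3$ adds a kernel dominated by the integrable function $|x|\br x^2|H_{xx}|e^{-t}$. This bounds $W\mc ZW^{-1}$ on $L^{4/3}$ and $L^4$. Next, the commutator of $\br t$ with $W\mc ZW^{-1}$ has a kernel dominated by $tW|H_{xx}|$, whose $L^2$ norm is $CR^{1/2}$. By Young's inequality it maps $L^{4/3}$ to $L^4$ with that norm. The claim follows.

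For small $\eta$ the Neumann series gives $\|J\|_{(R)}\ls1$. Since $\|WH_x\|_{4/3}\ls R^{1/4}$ and $\|tWH_x\|_4\ls R^{3/4}$, H\"older's inequality yields
\[
\br tW\,(|H_x|*|J|)\ls R .
\]
At the point $(t,x)$, choose $R^2=\max\{t,32\}$.
\end{proof}

To use this lemma we straighten the streamlines. On $[0,T_*]\times\R$ define $\psi_0$ by
\[
\mf u\,\p_x\psi_0=\int v_1F\dd v,\qquad\mf u\,\p_t\psi_0=-\int v_2F\dd v .
\]
Extend it to be independent of $t$ on each side of the strip, and let $\psi=\Phi\psi_0$. It does not depend on $T$. We have $\nabla\psi=(0,1)+\mc O(X)$, and \eqref{relax} gives
\begin{equation}\label{stream}
\ell_\psi:=-\psi_t/\psi_x=\ell(U)+O(\mf n),\qquad\psi_{xx}=O(\mf n).
\end{equation}
The map $\Psi(p)=(b_0\e^2t,\e\psi(p))$ is a diffeomorphism of $\R^2$. We identify functions of $p$ with functions of $\Psi(p)$.

\begin{lemma}\label{lem:lagr}
Let $w$ be smooth with bounded derivatives, and suppose $(\p_t+\p_x\Lambda_0)w=S+\p_xS'$ with $S,S'=\mc O(\mf r)$. In the variables $\Psi$, the function $\ms w=w/\psi_x$ satisfies
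\[
\ms w_t-B'\ms w_{xx}=J_x+\ms S,\qquad|\ms S|\ls|S|,\qquad|J|\le C_*\e\,\zeta*|\ms w_x|+C\zeta*(\mf r+\mf n[w]).
\]
Moreover $\|[\nabla w]\|_q\ls\|\ms w_x\|_q+\|\mf r+\mf n[w]\|_q$ for $1\le q\le\infty$.
\end{lemma}

\begin{proof}
In the variables $(t,\psi)$ the equation is
\[
\p_t\ms w=\p_\psi\big((\ell_\psi-\Lambda_0)w+S'\big)+S/\psi_x,\qquad\p_\psi\ms w=\psi_x^{-2}w_x+O(\mf n|w|).
\]
With $\Lambda_0^1=\Lambda_0-\Lambda_0[0]$ we have $\Lambda_0^11=\Lambda_01$. By the Poincar\'e inequality,
\begin{align*}
(\ell_\psi-\Lambda_0)w-B_0w_x={}&-(\Lambda_0[0]+B_0\p_x)w+\ell_\psi(1-\Phi)w\\
&+(\ell_\psi-\Lambda_01)\Phi w+O(X[\nabla w]).
\end{align*}
The first term is bounded by \eqref{m2} with $n=2$. The third is $O(\mf n[w])$ by \eqref{comm} and \eqref{stream}. The others have a factor $O(X)$ and are bounded by \eqref{m2} with $n=1$ and by \eqref{wt}. The same holds for $(\psi_x^{-2}-1)w_x$, and for the last term in $\mf n|w|\ls\mf n[w]+X|(1-\Phi)w|$.

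For $X\ll\e$, the change of variables turns $\zeta^2$ into a kernel bounded by $C_*\zeta$. Under a convolution with $\zeta$, $\mf n|w|$ may be replaced by $\mf n[w]$. Rescaling gives the bound on $J$. The last claim follows from \eqref{wt}.
\end{proof}

We now fix $\e$ so small that Lemma \ref{lem:kato} holds and that the coefficient $C_*\e$ is small enough for Lemma \ref{lem:green} and for absorption in $L^{4/3}$. The last ingredient bounds the acoustic flux through a contact layer.

\begin{lemma}\label{lem:cross}
For every $q\in\R^2$,
\[
\int\mf g(\Psi(p)-q)\,[y_\pm](p)\dd p\ls\|\mf s\|_1+X .
\]
\end{lemma}

\begin{proof}
Let $\Upsilon=2\mp x(\br t+x^2)^{-1/2}$. Then $|\Upsilon_x|=\br t^{-1/2}\br{x/\br t^{1/2}}^{-3}$ and $|\Upsilon_t|\ls|\Upsilon_x|^{1/2}\br t^{-3/4}$. The function $\mf w=|\Upsilon_x|+\br t^{-3/2}$ satisfies $|\nabla\mf w|\ls\mf w$ and $\nabla\Upsilon=\mc O(\mf w)$.

Take $\varphi(p)=\Upsilon(\kappa(\Psi(p)-q))$ in \eqref{kato}. By \eqref{slow}, for small $\kappa$ and $X\le\kappa$,
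\begin{align*}
-(\p_t+\Lambda_\pm^*\p_x)\mc F_\pm^*\varphi&=-\mc F_\pm(0)(\varphi_t+\lambda_\pm\varphi_x)+O(\kappa^2\mf w)\\
&\ge c\kappa|\Upsilon_x|-C\kappa\br t^{-3/2},
\end{align*}
where $\mf w$, $\Upsilon_x$ and $\br t$ are evaluated at $\kappa(\Psi-q)$. By \eqref{basic} the last term contributes $O(X)$. It remains to note that $\mf g(p)\ls|\Upsilon_x(\kappa p)|$, and that bounds by $\mf g\circ\Psi$ are preserved by convolution with $e^{-\alpha|\cdot|}$.
\end{proof}

\subsection{The a priori estimate}

\begin{proposition}\label{prop:apriori}
There are $\kappa,X_0>0$ and $C_2\ge1$ such that, under the assumptions of Section \ref{sec:loc} with $X\le X_0$,
\[
\|f(t)\|\le C_2\big(\delta_*+X^2+Xe^{-\kappa(T_*-t)}\big)\qquad(0\le t\le T_*).
\]
\end{proposition}

\begin{proof}
Define the norm
\[
\|w\|_*=\inf\{\|\mf m\|_1:\ \mf m\ge0,\ |w|\le(\mf g*\mf m)\circ\Psi\},
\]
and let $\mc E(T)=\|\mf q\|_1+\|N_0+N_1\|_*$. The function $y$ depends continuously on $T$ in $W^{2,1}\cap W^{2,\infty}$, and $\|[w]\|_*\ls\|w\|_1$. So $\mc E$ is continuous, and $\mc E(6)\ls X$ by \eqref{basic}. Put $Y=X+\mc E(T)$ and suppose $Y\le1$. Note that $\|\mf s\|_1\ls Y$. Choose $\mf m$ with $N_0+N_1\le\mf g*\mf m$ and $\|\mf m\|_1\le2Y$.

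\textit{Step 1. Contact waves.} By Cauchy-Schwarz, $\mf nN_0\ls\mf s+N_0^2\ls\mf s+Y\mf g^2*\mf m$. Apply Lemmas \ref{lem:lagr} and \ref{lem:green} to $y_0$, and use \eqref{m1} to bound $\nabla y_0$. We get
\begin{equation}\label{contact}
N_0+N_1\ls\mf g*(\mf s+Y\mf m),\qquad\|N_0\|_4+\|N_1\|_2\ls Y .
\end{equation}

Next, let $\mf r=\mf s+N_0N_1+N_0^3$. Since $\mf s$ is a majorant, $\|\mf s\|_{4/3}\ls\|\mf s\|_1$, and so $\|\mf r\|_{4/3}\ls Y$. Also $\mf nN_1\ls\mf r$. By Proposition \ref{prop:source}, $w=\p_xy_0$ solves $(\p_t+\p_x\Lambda_0)w=\p_x\mc O(\mf r)$. Lemma \ref{lem:lagr} with $S=0$ and the $L^{4/3}$ bound on $\mc Z$ give $\|[\nabla\p_xy_0]\|_{4/3}\ls Y$. The function $w=\p_ty_0$ solves the same equation with source $\mc O(\mf r)$, so \eqref{wt} bounds $\p_t^2y_0$. Thus $\|N_2\|_{4/3}\ls Y$.

\textit{Step 2. Closing the estimate.} Consider the terms of \eqref{def:q}. The first has integral $O(X^2)$ by \eqref{basic}. The purely acoustic ones are $O(XY)$ by \eqref{bilinear}. The mixed one is $O(Y^2)$ by Lemma \ref{lem:cross}. The last three are $O(Y^2)$ by Step 1 and H\"older's inequality. Together with \eqref{contact}, this gives
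\[
\|\mf q\|_1\ls Y^2,\qquad\mc E(T)\ls X+(X+\mc E(T))^2 .
\]
For small $X$, continuity yields $\mc E(T)\ls X$ on $[6,T_*]$. In particular $\|\mf q\|_1\ls X^2$.

\textit{Step 3. Conclusion.} Take $T=T_*$ and let $R(t)=\delta_*+X^2+Xe^{-\kappa(T-t)}$. We may assume $\kappa\le\min\{\alpha/2,b_0\e^2/32\}$. The bound on $\mf b$, \eqref{length} and \eqref{contact} give $\|[y](t)\|_{L^1_x}\ls R(t)$ for $0\le t\le T$. Hence also $\|[y](t)\|_{L^\infty_x}\ls R(t)$.

By \eqref{grad}, the variation of $\bar f(t)$ and the norm $\|u(t)\|_{L^1_x}$ are $O(R(t))$. By \eqref{cons}, $\ms mf(t)-\ms mf(0)$ is integrable in $x$, so $|U(t,-\infty)|\ls\delta_*$. Thus $|U|\ls R$, and $|\bar f|_3\ls R$ by \eqref{relax}. This proves the claim on $[2,T-2]$. On the two remaining intervals it follows from \eqref{apriori}.
\end{proof}

\section{Proof of the Main theorems}

We write $F^{\Kn}=M+\sqrt Mf^{\Kn}$ in the macroscopic variables $(x_1,x_2)$.

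\begin{theorem}\label{main1}
Let $\mf u>\sqrt{5/3}$. There are $\delta_0,\delta_1,\alpha,C>0$, depending only on $\mf u$, with the following property. If the inflow \eqref{inflow} has size $\delta\le\delta_0$, then for every $\Kn>0$ the problem \eqref{Boltzmann}, \eqref{inflow} has a unique mild solution with $|f^{\Kn}|_3\le\delta_1$. It is nonnegative, and
\begin{equation}\label{TV}
\sup_{x_1\ge0}\|f^{\Kn}(x_1)\|\le C\delta .
\end{equation}
For every bounded interval $I$ and every $x_1\ge0$,
\begin{equation}\label{equil}
\int_I\big|f^{\Kn}-\mc M(\ms mf^{\Kn})\big|_3\dd x_2\le C\delta\big(\Kn+|I|e^{-\alpha x_1/\Kn}\big).
\end{equation}
\end{theorem}

\begin{proof}
\textit{Step 1. The uniform bound.} Use the variables $(t,x)$, and let $f$ be given by Lemma \ref{lem:trunc} with $\kappa_1=\min\{\kappa/2,c_0\}$. Suppose first that $f_b$ has been mollified in $x$, which does not increase $\delta$. Then $|f_x|_3$ is bounded on bounded intervals of $t$.

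Put $\delta_*=C_1e^{3\kappa_1}\delta$, and choose $l\ge5$ with $3C_1C_2e^{\kappa_1(l+1)-\kappa l}\le1$. Let $X=3C_1C_2e^{\kappa_1(l+1)}\delta_*$. Choose $\delta_0$ so that $X\le\min\{X_0,\delta_1\}$ and $X^2\le\delta_*$.

We claim that $\|f(t)\|\le3C_2\delta_*$ on $[0,n]$ for every integer $n\ge0$. This holds for $n=0$. If it holds for $n$, then \eqref{growth} gives \eqref{apriori} with $T_*=n+1+l$, and the clipping does not act on $[0,T_*]$. Proposition \ref{prop:apriori} then gives the claim for $n+1$.

So $f$ solves \eqref{eq:f} in the half plane and satisfies \eqref{TV}. Estimate \eqref{equil} follows from \eqref{relax} and \eqref{basic} on letting $T\to\infty$. The Lipschitz dependence in Lemma \ref{lem:trunc}, in the norm $|z^\R|_3$, removes the mollification. Uniqueness is part of the same lemma.

\textit{Step 2. Positivity.} Let $z=F_-/\sqrt M$, where $F_-$ is the negative part of $F$. By \eqref{TV}, $z$ vanishes for $|v|\le N$, with $N\to\infty$ as $\delta_0\to0$. The collision frequency of $F$ is at least $\nu/2$, and the gain term is at least $-2\sqrt M\,\Gamma_+(\sqrt M+|f|,z)$. The operator $\Gamma_+(\sqrt M,\cdot)$ is bounded for $|\cdot|_3$, and the inflow is nonnegative. Integration along characteristics therefore gives
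\[
\sup|z|_3\le C(N^{-1}+\delta)\sup|z|_3 .
\]
Hence $z=0$.
\end{proof}

If $f_b$ does not depend on $x_2$, neither does the solution. Then $\ms mf$ is a constant, which we call $\mf M(f_b)$. Letting $|I|\to\infty$ in \eqref{equil} shows that $f$ converges exponentially to $\mc M(\mf M(f_b))$. This is the supersonic Knudsen layer (compare \cite{UYY}). The map $\mf M$ is Lipschitz by Lemma \ref{lem:trunc}, and $\mf M(\mc M(a))=a$ by uniqueness.

To identify the limit we use the theorem of Bressan-Guerra \cite[Theorem 1.1]{BG}. \textit{Consider a strictly hyperbolic system with a strictly convex entropy, each field of which is genuinely nonlinear or linearly degenerate. An $L^1$-continuous entropy weak solution, with values in the integrable functions of sufficiently small total variation, is a trajectory of the standard semigroup.} In particular, it is determined by its initial value.

\begin{theorem}\label{main2}
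In the setting of Theorem \ref{main1}, with $\delta_0$ decreased if necessary, there is $a(x_1,x_2)$ such that for every $R>0$, as $\Kn\to0$,
\[
\sup_{0\le x_1\le R}\int_{-R}^R|\ms mf^{\Kn}-a|\dd x_2+\int_0^R\!\!\int_{-R}^R|f^{\Kn}-\mc M(a)|_3\dd x_2\dd x_1\to0 .
\]
The parameters of the Maxwellian $M+\sqrt M\mc M(a)$ form a weak solution of \eqref{Euler}--\eqref{entropy}, and
\[
a(0,x_2)=\mf M(f_b(x_2,\cdot)),\qquad\sup|a|+\sup_{x_1}\mathrm{TV}\,a(x_1,\cdot)\le C\delta .
\]
If $f_b$ has compact support in $x_2$, then $a$ is the only entropy solution in $C([0,\infty);L^1)$ with this inlet value and small total variation. In general, $a$ coincides on $\{|x_2|+x_1/c_0<R\}$ with the solution whose inlet value is $\mathbf 1_{\{|x_2|<R\}}a(0,\cdot)$.
\end{theorem}

\begin{proof}
\textit{Step 1. Compactness.} By \eqref{TV} and \eqref{cons}, the moments $\ms mf^{\Kn}$ have bounded variation in $x_2$, and their $L^1$ increments in $x_1$ are Lipschitz, uniformly in $\Kn$. Every sequence $\Kn\to0$ thus has a subsequence along which they converge in $C_{\rm loc}([0,\infty);L^1_{\rm loc})$ to some $a$. By \eqref{equil}, $f^{\Kn}\to\mc M(a)$, and \eqref{cons} passes to the limit.

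For the entropy inequality let $F_\eta=F+\eta M$. Since $Q(F,F)=Q(F_\eta,F_\eta)-2\eta Q(F,M)$, the $H$-theorem gives
\[
\sum_{i=1,2}\p_{x_i}\int v_iF_\eta\log F_\eta\dd v\le C\Kn^{-1}\eta(1+|\log\eta|).
\]
Let $\eta\to0$ and then $\Kn\to0$. The bound $0\le F\ls\sqrt M$ justifies both limits, and we obtain \eqref{entropy}.

\textit{Step 2. Locality and the inlet value.} Suppose that two inflows differ by at most $\varsigma$ for $|x_2-\bar x|<R$. Lemma \ref{lem:trunc} shows that the solutions differ, in the norm $|\cdot|_3$, by at most
\begin{equation}\label{local}
Ce^{\kappa_1x_1/\Kn}\Big(\varsigma+e^{c_0\kappa_1(|x_2-\bar x|-R)/\Kn}\Big).
\end{equation}
Let $\bar x$ be a continuity point of $f_b$, and compare with the constant inflow $f_b(\bar x,\cdot)$. Taking $x_1=0$ and letting $\Kn\to0$, then $R\to0$, identifies $a(0,\cdot)$ almost everywhere.

Now compare $f_b$ with $\mathbf 1_{\{|x_2|<R\}}f_b$, whose size is at most $3\delta$. By \eqref{local} with $\varsigma=0$, the limits agree on $\{|x_2|+x_1/c_0<R\}$. It remains to prove uniqueness for compactly supported inlet values. This will also show that the whole family converges.

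\textit{Step 3. Uniqueness.} The system \eqref{Euler} is not strictly hyperbolic, so we first reduce it by the substitution of Munk-Prim \cite{MP}. Let $\psi$ be the stream function of a solution. The map $(x_1,x_2)\mapsto(x_1,\psi)$ is bi-Lipschitz. In these variables, \eqref{Euler} implies that $\mathbf u_3$ and
\[
\mf h=\tfrac12(\mathbf u_1^2+\mathbf u_2^2)+\tfrac52\theta
\]
depend only on $\psi$, and \eqref{entropy} says that $\log(\theta^{3/2}/\rho)$ is nondecreasing in $x_1$. Let $\bar{\mf h}=\frac12(\mf u^2+5)$ and $\mu=(\bar{\mf h}/\mf h)^{1/2}$. The state
\[
\big(\rho/\mu^2,\ (\mu\mathbf u_1,\mu\mathbf u_2,0),\ \mu^2\theta\big)
\]
has the same pressure, planar momentum flux and streamlines. So it is again an entropy solution, now with $\mathbf u_3=0$ and $\mf h=\bar{\mf h}$.

These two conditions are linear in the conserved variables, and they define an invariant $3\times3$ subsystem. It is strictly hyperbolic. Its middle field is linearly degenerate, and its acoustic fields are genuinely nonlinear \cite{CZZ}. The entropy $\int v_1M_{\rho,\mathbf u,\theta}\log M_{\rho,\mathbf u,\theta}\dd v$ has Hessian equal to the identity at $a=0$, so it is strictly convex nearby. By \cite{BG}, the reduced solution is determined by its inlet value. It determines the streamlines, along which $\mf h$ and $\mathbf u_3$ keep their inlet values. Hence it determines the original solution.
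\end{proof}

\end{document}
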